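\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\rO}{\widetilde\Omega}

\begin{document}

\title{Free actions of finite groups\\ that do not bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask when a free action of a finite group $G$ on a closed manifold bounds an action with arbitrary stabilizers. The answer was known for surfaces. In Section~\ref{arb}, we give it for unitary manifolds of every dimension: the action bounds if and only if its quotient is null-bordant in a smooth compactification of an algebraic approximation of $BG$. In Sections~\ref{pro} and~\ref{hyp}, we show that the homology of a torsion-free, virtually special hyperbolic group survives, in all degrees $n\geq 2$, in the equivariant bordism of its finite quotients. In Section~\ref{three}, we deduce that a closed oriented 3--manifold has a finite regular cover whose deck action does not bound if and only if its simplicial volume is positive. This answers a question of Frenkel. In Section~\ref{univ}, we prove that the reduced unitary bordism of any simply connected finite complex whose reduced homology has odd order is, through any prescribed degree, a direct summand of the equivariant unitary bordism of some finite group. Consequently these equivariant bordism modules, once conjectured to be free, have unbounded projective dimension.
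\end{abstract}

\section{Preliminaries}\label{prel}

All manifolds and actions are smooth, and $G$ always denotes a finite group. A $G$--manifold $M$ is \emph{oriented} if it has an orientation preserved by $G$. It is \emph{unitary} if some $TM\oplus\R^k$ has a $G$--invariant complex structure, with $G$ acting trivially on $\R^k$. We write $\Omega^{SO,G}_n$ and $\Omega^{U,G}_n$ for the corresponding bordism groups of closed $n$--dimensional $G$--manifolds, and we say that $M$ \emph{bounds} if its class is zero. No condition is put on the stabilizers of the manifolds or of the bordisms. The ordinary bordism groups of a space $Z$ are $\Omega^{SO}_n(Z)$ and $\Omega^U_n(Z)$, and a tilde marks the reduced groups. Homology has integer coefficients.

Let $G$ be a finite quotient of a group $\Gamma$, and let $f\colon N\to B\Gamma$ be a map from a closed manifold. We write $N_G$ for the induced principal $G$--bundle over $N$, regarded as a free $G$--manifold. If $\Gamma=\pi_1N$ and $f$ is the classifying map, then $N_G$ is a regular cover with its deck action. A statement holds for \emph{all large} finite quotients if it holds whenever the kernel lies in a certain subgroup of finite index.

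For a compact $G$--manifold $M$, let $M^e$ be the union of those components that no element $g\neq1$ fixes pointwise. This is the \emph{fully effective} part of $M$, in the terminology of \cite{F}. An invariant collar shows that $\partial(M^e)=(\partial M)^e$. If $\dim M=n$, then the stabilizers of points of $M^e$ embed in $O(n)$.

Call a finite group \emph{$j$--abelian} if it has an abelian subgroup of index at most $j$. This property passes to subgroups and quotients. By Jordan's theorem, there is a number $J(n)$ such that all finite subgroups of $O(n)$ are $J(n)$--abelian.

Let $S_j(G)$ be the $G$--set of all left cosets of all $j$--abelian subgroups of $G$. Let $E_jG$ be the realization of the simplicial set whose set of $t$--simplices is $S_j(G)^{t+1}$, and put
\[B_jG=E_jG/G.\]
The fixed set in $E_jG$ of a subgroup is contractible if the subgroup is $j$--abelian, and empty otherwise. So a $G$--complex with $j$--abelian stabilizers has a $G$--map to $E_jG$, unique up to $G$--homotopy. The cosets of the trivial subgroup span $EG\subset E_jG$, whence $BG\subset B_jG$. Taking images of cosets makes the pair $(B_jG,BG)$ a functor of $G$.

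A \emph{derived orbifold} is a triple $(\mathcal U,\mathcal E,s)$ consisting of an orbifold, a vector bundle and a section. It is compact if $s^{-1}(0)$ is compact, and unitary if $T\mathcal U-\mathcal E$ has a stable complex structure. If, near $s^{-1}(0)$, the orbifold $\mathcal U$ is a manifold and $s$ is transverse to zero, then the triple is equivalent to the manifold $s^{-1}(0)$. We quote the following from a preprint of Abouzaid and Bai \cite[Theorems 1.20 and 1.21]{AB}.

\begin{theorem}\label{AB}
Let $Z$ be a space.

{\rm(i)} There is a natural $\Omega^U_*$--linear map from the bordism group of closed unitary orbifolds over $Z$ to $\Omega^U_*(Z)$ that is the identity on manifolds.

{\rm(ii)} If a closed unitary manifold over $Z$ bounds a compact unitary derived orbifold over $Z$, then its class in $\Omega^U_*(Z)$ is zero.
\end{theorem}

Our results on oriented bordism, and Corollaries~\ref{summand} and~\ref{dimension}, do not depend on this theorem.

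The question of which free actions bound goes back to Conner and Floyd \cite{CF}. Frenkel \cite{F} studied the part of three-dimensional oriented bordism that is detected by points with non-cyclic stabilizer. He asked whether this is all of the fully effective bordism group, that is, whether every free action on a closed oriented 3--manifold bounds. In the unitary setting, the evenness conjecture (see \cite{U}) asserted that $\Omega^{U,G}_*$ is a free $\Omega^U_*$--module on generators of even degree. It would imply that a free action bounds whenever its quotient does. Samperton \cite{Sa} disproved it by finding free actions on surfaces that do not bound. \'Angel, Samperton, Segovia and Uribe \cite{ASSU} showed that the obstruction for surfaces is exactly the Bogomolov multiplier, and they left dimension three open. Our answers are Theorems~\ref{criterion}, \ref{main}, \ref{volume} and~\ref{universal}.

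\section{Arbitrary groups}\label{arb}

We begin with an obstruction that uses only the bound on stabilizers given by Jordan's theorem.

\begin{proposition}\label{theta}
Let $j\geq J(d+1)$. For $n\leq d$, there are homomorphisms

{\rm(i)} $\theta\colon\Omega^{SO,G}_n\to H_n(B_jG)$ and

{\rm(ii)} $\theta^U\colon\Omega^{U,G}_n\to\Omega^U_n(B_jG)$

\noindent that send a free $G$--manifold $M$ to the class of $M/G\to BG\subset B_jG$. The map $\theta^U$ is $\Omega^U_*$--linear in this range of degrees.
\end{proposition}

\begin{proof}
A closed $G$--manifold $M$ of dimension $n$ gives a map $M^e/G\to B_jG$, unique up to homotopy. A bordism $W$ gives a map $W^e/G\to B_jG$ extending those on its boundary.

(i) Since orientation is preserved, the fixed set in $W^e$ of an element $g\neq1$ has codimension at least two. So, in an equivariant triangulation, the simplices of codimension zero and one are permuted freely. The oriented top simplices of $W^e/G$ therefore form a chain whose boundary is the corresponding chain of $\partial W^e/G$. In the same way $M^e/G$ has a fundamental cycle. Let $\theta[M]$ be the class of its image in $B_jG$.

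(ii) Regard $M^e/G$ and $W^e/G$ as unitary orbifolds over $B_jG$, and apply Theorem~\ref{AB}(i).
\end{proof}

For unitary manifolds there is a complete obstruction. Fix $n$. Choose a complex representation $V$ of $G$ and let $U\subset V$ be the set where $G$ acts freely. Assume that $V\setminus U$ has real codimension at least $n+2$; a large multiple of any faithful representation will do. Then $U$ is $n$--connected. So a closed free $G$--manifold $M$ of dimension $n$ has a $G$--map $h\colon M\to U$, unique up to $G$--homotopy. Let $X$ be any smooth complex projective variety containing $U/G$ as a dense Zariski open subset. Such varieties exist by resolution of singularities.

\begin{theorem}\label{criterion}
A closed unitary $n$--manifold $M$ with a free $G$--action bounds if and only if the map $M/G\to U/G\subset X$ represents zero in $\Omega^U_n(X)$.
\end{theorem}

\begin{proof}
Put $\mathbb P=\mathbb P(V\oplus\C)\supset V$. Take the closure in $\mathbb P\times X$ of the graph of $U\to U/G$, and resolve its singularities equivariantly without changing its smooth locus \cite{BM}. We obtain a smooth projective $G$--variety $Y\supset U$, a $G$--map $b\colon Y\to\mathbb P$ and a $G$--invariant map $\pi\colon Y\to X$. The graph is closed in $U\times X$. It is also closed in $\mathbb P\times U/G$, because $U\to U/G$ is proper. Hence
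\[b^{-1}(U)=U=\pi^{-1}(U/G).\]

To prove ``if'', let $k\colon W\to X$ be a unitary null-bordism of $M/G\to X$. Over $U/G$ the map $\pi$ is a covering, so $k$ is transverse to $\pi$ near $\partial W$. Perturb $k$ away from $\partial W$ to make it transverse to $\pi$ everywhere. This is ordinary transversality, as $G$ acts trivially on $W$ and $X$. Then $W'=W\times_XY$ is a compact $G$--manifold with boundary $(M/G)\times_{U/G}U=M$. Omitting pullbacks from the notation, we have an exact sequence of $G$--bundles
\[0\to TW'\to TW\oplus TY\to TX\to0 .\]
Choose a complex bundle $\xi$ on $X$ with $TX\oplus\xi\cong\C^r$. We get an isomorphism $TW'\oplus\C^r\cong TW\oplus TY\oplus\xi$, with trivial action on $\C^r$. It makes $W'$ a unitary $G$--manifold. Along the boundary, $d\pi\colon TY\to TX$ is a complex linear isomorphism and can be used to split the sequence. So the structure induced on $M$ is the given one.

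To prove ``only if'', let $M=\partial W$ for a compact unitary $G$--manifold $W$. Extend $h$ to a smooth $G$--map $h\colon W\to V$ by averaging. Put $Y_0=b^{-1}(V)$ and consider the derived orbifold with boundary given by
\[\mathcal U=(W\times Y_0)/G,\qquad \mathcal E=(W\times Y_0\times V)/G,\qquad s(w,y)=b(y)-h(w).\]
It is unitary, it maps to $X$ by $\pi$, and it is compact because $b\colon Y_0\to V$ is proper. Over $\partial W$, the zero set is the graph of $h$ and lies in $M\times U$. There the action is free, and the derivative of $s$ along $U$ is the identity of $V$. So the boundary is equivalent to the unitary manifold $M/G$ with its map to $X$. Theorem~\ref{AB}(ii) completes the proof.
\end{proof}

\begin{corollary}
Suppose that $H_q(X)$ is torsion-free for all $q\leq n$. Then a closed unitary $n$--manifold $M$ with a free $G$--action bounds if and only if $[M/G]=0$ in $\Omega^U_n$.
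\end{corollary}

\begin{proof}
The differentials of the Atiyah--Hirzebruch spectral sequence have finite images, so $\Omega^U_n(X)$ is torsion-free. The group $\rO^U_n(U/G)=\rO^U_n(BG)$ is finite and therefore maps to zero in it. Thus the class in Theorem~\ref{criterion} is the image of $[M/G]$ under the split injection $\Omega^U_n\to\Omega^U_n(X)$.
\end{proof}

The torsion of $H_2(X)$ is dual to the unramified Brauer group of $\C(V)^G$, which is the Bogomolov multiplier of $G$ \cite{Bo}. So Theorem~\ref{criterion} extends the criterion of \cite{ASSU} to all dimensions. It is hard to compute with $X$, however. To produce actions that do not bound, we shall use Proposition~\ref{theta}.

\section{Profinite groups}\label{pro}

In this section, we compare $BG$ with $B_jG$ as $G$ runs over the finite quotients of a suitable profinite group. The guiding fact is that, for a torsion-free hyperbolic group, a classifying space for the family of cyclic subgroups is obtained by coning off lines \cite{JL}. We replace that construction by a localization argument.

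Fix a prime $p$ and an integer $j\geq1$. In the three lemmas below, $P$ is a pro-$p$ group all of whose finitely generated closed subgroups are free pro-$p$, and $G$ runs over its finite continuous quotients. In particular, $P$ is torsion-free. For $1\neq g\in P$, let $N(g)$ be the normalizer of the closed subgroup generated by $g$.

\begin{lemma}\label{normalizer}
{\rm(i)} The group $N(g)$ is procyclic and is its own normalizer. If $g,h\neq1$ commute, then $N(g)=N(h)$.

{\rm(ii)} A closed subgroup of $P$ whose image in every $G$ is $j$--abelian is procyclic.
\end{lemma}

\begin{proof}
(i) Any two elements of $N(g)$ generate, together with $g$, a free pro-$p$ group of finite rank with a non-trivial procyclic normal subgroup. Such a group is procyclic \cite[Section 8.6]{RZ}. So $N(g)$ is abelian and all its finite quotients are cyclic; that is, it is procyclic. If $h\neq1$ commutes with $g$, then $h$ lies in the abelian group $N(g)$, so $N(g)\subset N(h)$. Equality follows by symmetry. Taking for $h$ a generator of $N(g)$ shows that $N(g)$ is its own normalizer.

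(ii) Let $a,b\neq1$ lie in the subgroup, and put $e=j!$. The non-trivial elements $a^e$ and $b^e$ commute, since their images commute in every $G$. By (i), $N(a)=N(a^e)=N(b^e)=N(b)$. So the subgroup is contained in $N(a)$.
\end{proof}

For a profinite $P$--space $Y$, let $C(Y)$ be the discrete $P$--module of locally constant functions $Y\to\Fp$. Evaluation at $y\in Y$ gives a map $H^s(P;C(Y))\to H^s(P_y;\Fp)$, where $P_y$ is the stabilizer.

\begin{lemma}\label{local}
{\rm(i)} If $F\subset Y$ is closed and invariant, then the restriction map $H^s(P;C(Y))\to H^s(P;C(F))$ is onto.

{\rm(ii)} A class in $H^s(P;C(Y))$ is zero if it maps to zero in $H^s(P_y;\Fp)$ for every $y\in Y$.
\end{lemma}

\begin{proof}
The invariant clopen sets $O\supset F$ form a neighbourhood basis of $F$. So $C(F)=\varinjlim C(O)$, and $H^s(P;C(F))=\varinjlim H^s(P;C(O))$. Each $C(O)$ is a direct summand of $C(Y)$, which proves (i).

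For an orbit $F=Py$, Shapiro's lemma gives $H^s(P;C(F))=H^s(P_y;\Fp)$. So a class as in (ii) vanishes on an invariant clopen neighbourhood of each orbit. By compactness, $Y$ is a finite disjoint union of invariant clopen sets on which the class vanishes.
\end{proof}

Put $S=\varprojlim S_j(G)$. A point of $S$ is a coset of a closed subgroup whose images are all $j$--abelian. By Lemma~\ref{normalizer}(ii), these subgroups are exactly the procyclic ones. Thus all stabilizers in $S^{t+1}$ are procyclic, and every procyclic subgroup fixes a point of $S$. Since $\Z_p$ has cohomological dimension one, Lemma~\ref{local}(ii) gives
\begin{equation}\label{rows}
H^s(P;C(S^{t+1}))=0\qquad(s\geq2).
\end{equation}
The alternating sums of the face maps give an exact sequence of $P$--modules
\begin{equation}\label{resolution}
0\to\Fp\to C(S)\to C(S^2)\to C(S^3)\to\cdots .
\end{equation}
(A non-equivariant contraction is obtained by inserting a fixed first coordinate.) So the groups $D^t=H^1(P;C(S^{t+1}))$, $t\geq0$, form a cochain complex, whose differential we denote by $\delta$.

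\begin{lemma}\label{acyclic}
$H^t(D)=0$ for all $t\geq1$.
\end{lemma}

\begin{proof}
Represent $\phi\in D^t$ by a continuous crossed homomorphism $z\colon P\to C(S^{t+1})$. For $y\in S^{t+1}$ and $g\in P_y$, put $\phi(y;g)=z(g)(y)$. This value does not depend on the choice of $z$. It is a locally constant function on the compact space $\{(y,g):gy=y\}$. It is additive in $g$ and satisfies $\phi(hy;hgh^{-1})=\phi(y;g)$. By Lemma~\ref{local}(ii), these values determine $\phi$. We have
\begin{equation}\label{delta}
\delta\phi(y_0,\dots,y_{t+1};g)=\sum_i(-1)^i\phi(y_0,\dots,\hat y_i,\dots,y_{t+1};g).
\end{equation}
Note that if $\phi(y;g)\neq0$, then $g$ is a topological generator of $P_y\cong\Z_p$.

Send $g\in P$ to the conjugacy classes of the cyclic subgroups that it generates in the various $G$. This defines a continuous map $\tau$ from $P$ onto a profinite space $T$. By compactness, $\tau(g)=\tau(g')$ if and only if $g$ and $g'$ generate conjugate closed subgroups.

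We first show that classes can be cut off over $T$. Let $O\subset T$ be clopen, and let $\phi\in D^t$. Consider the set of $y$ for which $\phi(y;g)\neq0$ for some $g$ with $\tau(g)\in O$, and the analogous set for $T\setminus O$. Both are compact and invariant. They are disjoint, because any such $g$ generates $P_y$. Multiply $\phi$ by the characteristic function of an invariant clopen set that contains the first set and misses the second. We get a class $\phi_O\in D^t$ with
\[\phi_O(y;g)=\begin{cases}\phi(y;g)&\text{if }\tau(g)\in O,\\ 0&\text{otherwise.}\end{cases}\]
By \eqref{delta}, $\delta(\phi_O)=(\delta\phi)_O$.

Now let $t\geq1$, $\delta\phi=0$ and $c\in P$. We claim that there is a $\psi\in D^{t-1}$ such that
\begin{equation}\label{stalk}
\phi(y;c)=\delta\psi(y;c)\quad\text{for all $y\in S^{t+1}$ fixed by $c$.}
\end{equation}
For $c=1$, take $\psi=0$. Otherwise, put $N=N(c)$ and choose a point $x\in S$ fixed by $N$. The fixed set $F\subset S^t$ of $c$ is closed and $N$--invariant. Suppose that $hF$ meets $F$. Then $c$ and $hch^{-1}$ lie in a common stabilizer, so they commute. By Lemma~\ref{normalizer}(i), $hNh^{-1}=N$ and so $h\in N$. Therefore $PF\cong P\times_NF$. By Lemma~\ref{local}(i) and Shapiro's lemma, the restriction map
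\[D^{t-1}\to H^1(P;C(PF))\cong H^1(N;C(F))\]
is onto. Choose $\psi$ mapping to the pullback of $\phi$ along the $N$--map $F\to S^{t+1}$, $y\mapsto(x,y)$. Then $\psi(y;c)=\phi(x,y;c)$ for all $y\in F$. By \eqref{delta}, the equation $\delta\phi(x,y_0,\dots,y_t;c)=0$ is exactly \eqref{stalk}.

By additivity and conjugation invariance, \eqref{stalk} implies that $(\phi-\delta\psi)(y;g)=0$ whenever $\tau(g)=\tau(c)$. The pairs $(y,g)$ at which $\phi-\delta\psi$ is non-zero form a compact set, so their images $\tau(g)$ miss a neighbourhood of $\tau(c)$. Hence $\phi_O=\delta(\psi_O)$ for every clopen subset $O$ of that neighbourhood. Partition $T$ into finitely many clopen sets of this kind and add. We find that $\phi$ is a coboundary.
\end{proof}

\begin{theorem}\label{vanishing}
Let $\Pi$ be a profinite group whose finitely generated closed pro-$p$ subgroups are free pro-$p$. Then, with $G$ running over its finite continuous quotients,
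\[\varinjlim H^q(B_jG,BG;\Fp)=0\qquad\text{for all }q\geq3 .\]
\end{theorem}

\begin{proof}
Let $P$ be a Sylow pro-$p$ subgroup of $\Pi$. Its image $P_G$ in $G$ is a Sylow $p$--subgroup. The group $H^q(B_jG,BG;\Fp)$ is the cohomology of the $G$--invariant cochains of $(E_jG,EG)$. Averaging over $G/P_G$ shows that it injects into the cohomology of the $P_G$--invariant cochains. The latter is $H^q(B_jP_G,BP_G;\Fp)$, because $E_jP_G\subset E_jG$ and $EP_G\subset EG$ are $P_G$--homotopy equivalences. These injections are restriction maps, so they are compatible as $G$ varies. We may therefore assume that $\Pi=P$.

The resolution \eqref{resolution} gives a spectral sequence
\[E_1^{t,s}=H^s(P;C(S^{t+1}))\ \Longrightarrow\ H^{s+t}(P;\Fp).\]
Its bottom row is the direct limit of the simplicial cochain complexes of the spaces $B_jG$. Compare \eqref{resolution} with the standard resolution by means of the inclusion $P\subset S$. This identifies the edge homomorphism with the restriction map
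\[\varinjlim H^q(B_jG;\Fp)\to\varinjlim H^q(BG;\Fp)=H^q(P;\Fp).\]
By \eqref{rows} and Lemma~\ref{acyclic}, the only term of $E_2$ outside the bottom row that can be non-zero is $E_2^{0,1}$. So the restriction map is onto for $q\geq2$ and injective for $q\geq3$. The exact sequence of the pair finishes the proof.
\end{proof}

\section{Hyperbolic groups}\label{hyp}

In this section, $\Gamma$ is a torsion-free word-hyperbolic group that is \emph{virtually special}: some subgroup of finite index is the fundamental group of a compact special cube complex. Examples are the fundamental groups of closed hyperbolic surfaces, of closed hyperbolic 3--manifolds \cite{Ag}, and of closed arithmetic hyperbolic manifolds of simple type in every dimension \cite{HW}.

The space $B\Gamma$ has the homotopy type of a finite complex. We use two further facts, both from the paper \cite{WZ} of Wilton and Zalesskii. First, $\Gamma$ is good in the sense of Serre. In particular, $\varinjlim H^*(BG;\Fp)\to H^*(B\Gamma;\Fp)$ is an isomorphism, where $G$ runs over the finite quotients of $\Gamma$. Second, every finitely generated closed pro-$p$ subgroup of the profinite completion of $\Gamma$ is free pro-$p$ \cite[Theorem F]{WZ}.

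\begin{proposition}\label{extension}
Let $F$ be a simply connected space whose homotopy groups are finite and almost all zero, and let $j\geq1$. Then any map $B\Gamma\to F$ factors, up to homotopy, through $B\Gamma\to BG\subset B_jG$ for all large finite quotients $G$.
\end{proposition}

\begin{proof}
Let $C_G$ be the mapping cylinder of the simplicial map $B\Gamma\to B_jG$. The pairs $(C_G,B\Gamma)$ form an inverse system. Goodness, Theorem~\ref{vanishing} and the exact sequence of a triple give
\[\varinjlim H^q(C_G,B\Gamma;A)=0\qquad(q\geq3)\]
for $A=\Fp$ and every $p$. By induction on the order, the same holds for every finite abelian group $A$.

Let $F_q$ be the Postnikov stages of $F$; the stage $F_1$ is a point. Suppose that $q\geq2$ and that $B\Gamma\to F_{q-1}$ has been extended over $C_G$. The obstruction to lifting this extension to $F_q$, relative to $B\Gamma$, lies in $H^{q+1}(C_G,B\Gamma;\pi_qF)$. It is natural, so it vanishes after passing to a larger quotient. After finitely many steps we reach $F$. A factorization for one quotient gives one for every larger quotient.
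\end{proof}

\begin{theorem}\label{main}
{\rm(i)} Let $n\geq2$ and $m\geq1$. For all large finite quotients $G$ of $\Gamma$, there is a homomorphism
\[\lambda\colon\Omega^{SO,G}_n\to H_n(B\Gamma)\otimes\Z/m\]
such that $\lambda[N_G]=f_*[N]\otimes1$ for every closed oriented $n$--manifold $N$ and every map $f\colon N\to B\Gamma$.

{\rm(ii)} Let $F$ be an $MU$--module spectrum whose homotopy groups are finite and vanish outside degrees $2,\dots,d$. Let $u\in F^0(B\Gamma)$. For all large finite quotients $G$ of $\Gamma$, there is an $\Omega^U_*$--linear map
\[\lambda\colon\Omega^{U,G}_*\to\pi_*F\]
such that $\lambda[N_G]=\langle u,[N,f]\rangle$ for every closed unitary manifold $N$ and every map $f\colon N\to B\Gamma$.
\end{theorem}

\begin{proof}
(i) The group $A=H_n(B\Gamma)\otimes\Z/m$ is finite. Choose $u\in H^n(B\Gamma;A)$ whose evaluation on $H_n(B\Gamma)$ is the quotient map. Put $j=J(n+1)$. By Proposition~\ref{extension} for $K(A,n)$, the class $u$ is the pullback of a class $u_G\in H^n(B_jG;A)$ for all large $G$. Set $\lambda(x)=\langle u_G,\theta(x)\rangle$ and use Proposition~\ref{theta}(i).

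(ii) Put $j=J(d+1)$. By Proposition~\ref{extension} for $\Omega^\infty F$, the class $u$ is the pullback of a class $u_G\in F^0(B_jG)$ for all large $G$. Set $\lambda(x)=\langle u_G,\theta^U(x)\rangle$ in degrees at most $d$, and $\lambda=0$ in higher degrees. The Kronecker pairing is $\Omega^U_*$--linear and $\pi_*F$ vanishes above degree $d$, so $\lambda$ is linear.
\end{proof}

\begin{corollary}
Let $N$ be a closed $n$--manifold, $n\geq2$, with a map $f\colon N\to B\Gamma$.

{\rm(i)} If $N$ is oriented and $f_*[N]\neq0$, then for all large $G$ the action on $N_G$ does not bound. In particular, this holds for the deck actions of every closed oriented hyperbolic manifold with virtually special fundamental group.

{\rm(ii)} If $N$ is unitary, then $N_G$ bounds a unitary $G$--manifold for every finite quotient $G$ if and only if $[N,f]$ lies in the $\Omega^U_*$--submodule generated by $\Omega^U_1(B\Gamma)$.
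\end{corollary}

\begin{proof}
(i) As $H_n(B\Gamma)$ is finitely generated, $f_*[N]$ is non-zero modulo some $m$.

(ii) Each class in $\Omega^U_1(BG)=H_1(BG)$ is represented by the free $G$--manifold $G\times_CS^1$, for some cyclic subgroup $C$ acting by rotations. This bounds $G\times_CD^2$, which proves ``if''.

For the converse, take for $B\Gamma$ a finite complex $K$ with one vertex, and put $Z=K/K^1$. The trivial quotient shows that $[N,f]$ is a reduced class. Suppose that its image in the finitely generated group $\rO^U_n(Z)$ is non-zero. Then this image is not divisible by some $m$. Let $F$ be the Postnikov truncation, in degrees at most $n$, of the mod $m$ reduction of $MU\wedge Z$. Theorem~\ref{main}(ii), for the natural class $u\in F^0(K)$, gives $\lambda[N_G]\neq0$, a contradiction. So $[N,f]$ comes from $\rO^U_n(K^1)=\Omega^U_{n-1}\otimes H_1(K^1)$.
\end{proof}

\section{Fundamental groups of 3--manifolds}\label{three}

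In this section, we determine the 3--manifolds all of whose deck actions bound. All $G$--manifolds here are oriented.

A \emph{graph manifold} is a closed oriented 3--manifold that can be cut along disjoint tori into circle bundles over compact surfaces. By geometrization and a theorem of Soma \cite{So}, the simplicial volume $\|N\|$ of a closed connected oriented 3--manifold vanishes exactly when $N$ is a connected sum of graph manifolds. If $\|N\|>0$, then by a theorem of Sun \cite[Theorem 1.2]{Su}, every closed connected oriented 3--manifold is the target of a degree one map from some finite cover of $N$.

\begin{theorem}\label{volume}
Let $N$ be a closed connected oriented 3--manifold.

{\rm(i)} If $\|N\|=0$, then every free action of a finite group with quotient $N$ bounds.

{\rm(ii)} If $\|N\|>0$ and $m\geq1$, then for all large finite quotients $G$ of $\pi_1N$, the order of $[N_G]$ in $\Omega^{SO,G}_3$ is divisible by $m$.
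\end{theorem}

The proof of (i) is an equivariant form of the classical description of graph manifolds as boundaries of plumbings (see \cite{Ne}).

\begin{proof}
(i) A connected sum is bordant over $BG$ to the disjoint union of its summands. So we may assume that $N$ is a graph manifold. Give its pieces the structure group $O(2)$, in such a way that on each cutting torus the two fibrations are linear for a common affine structure.

Let $M\to N$ be a principal $G$--bundle. The components of the preimages of the fibres make the pieces of $M$ into circle bundles, on which $G$ acts by $O(2)$--bundle maps. Let $T\subset M$ be a torus lying over a cutting torus. Its stabilizer $A$ preserves its two sides and acts on $T$ by translations. Let $v,w\in H_1(T)$ be the classes of the fibres from the two sides. By the Euclidean algorithm, there is a sequence $v=v_0,v_1,\dots,v_r=w$, $r\geq1$, in which any two consecutive terms form a basis. Insert at $T$ further pieces $T\times I$, fibred by linear circles in the classes $v_1,\dots,v_{r-1}$. These fibrations are $A$--invariant, so we can do this equivariantly for all the tori. We may therefore assume that $v$ and $w$ always form a basis.

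Shrink the pieces, leaving a collar $T\times[-1,1]$ around each torus. Along each piece in $M\times\{1\}$, attach its associated disc bundle to $M\times[0,1]$, and round the corners. The result is an oriented $G$--manifold of dimension four. Its boundary consists of $M$ and one further component for each torus $T$. That component is $T\times[-1,1]$ with two solid tori attached, with meridians $v$ and $w$. So it is $S^3\subset\C^2$, with $A$ acting by diagonal unitary matrices. Filling in $G\times_AD^4$ for each orbit of tori shows that $M$ bounds.

(ii) Choose a closed oriented hyperbolic 3--manifold $K$, a finite cover $N'\to N$ and a degree one map $N'\to K$. The group $\Gamma=\pi_1K$ is virtually special \cite{Ag}. Put $j=J(4)$. By Proposition~\ref{extension}, there are a finite quotient $Q$ of $\Gamma$ and a class $u\in H^3(B_jQ;\Z/m)$ that takes the value $1$ on the image of $[K]$.

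Let $G$ be any finite quotient of $\pi_1N$ whose kernel lies in the kernel of $\pi_1N'\to\Gamma\to Q$. Let $G'\subset G$ be the image of $\pi_1N'$. Then $N_G/G'=N'$, and $\pi_1N'\to Q$ factors through $G'$. Restriction of the action gives the first map in the composite
\[\Omega^{SO,G}_3\to\Omega^{SO,G'}_3\xrightarrow{\ \theta\ }H_3(B_jG')\to H_3(B_jQ)\xrightarrow{\ u\ }\Z/m .\]
This composite sends $[N_G]$ to $1$. The order of $[N_G]$ is finite because $\Omega^{SO}_3(BG)=H_3(BG)$ is finite, and so it is divisible by $m$.
\end{proof}

Frenkel's question concerns the map from $\Omega^{SO}_3(BG)$ to the bordism group $\hat\Omega_3(G)$ of fully effective actions. He showed that its cokernel is an elementary abelian 2--group described by fixed point data.

\begin{corollary}
The map $\Omega^{SO}_3(BG)\to\hat\Omega_3(G)$ is not always zero. For every $m\geq1$, there is a finite group $G$ for which its image contains an element of order $m$.
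\end{corollary}

\begin{proof}
The assignment $M\mapsto M^e$ shows that $\hat\Omega_3(G)$ is a direct summand of $\Omega^{SO,G}_3$. Apply Theorem~\ref{volume}(ii).
\end{proof}

\section{Groups obtained by hyperbolization}\label{univ}

In this section, we show that equivariant bordism of finite groups contains the odd-primary bordism of arbitrary finite complexes. The statement is in the spirit of the theorem of Kan and Thurston \cite{KT}.

We use the following consequence of strict hyperbolization. For every closed connected oriented smooth manifold $N$ of dimension at least two, there are a closed connected aspherical oriented smooth manifold $K$ and a degree one map $K\to N$ such that $\pi_1K$ is word-hyperbolic and virtually special. The construction is that of Charney and Davis \cite[Section 7]{CD}. Virtual specialness is a theorem of Lafont and Ruffoni \cite[Theorem 1.2]{LR}.

\begin{theorem}\label{universal}
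Let $Z$ be a simply connected finite complex whose reduced homology is finite of odd order, and let $d\geq2$. There are a finite group $G$ and an $\Omega^U_*$--linear map
\[\iota\colon\rO^U_*(Z)\to\Omega^{U,G}_*\]
whose image consists of classes of free actions and which has the following properties.

{\rm(i)} For $n\leq d$, the Thom homomorphism $\rO^U_n(Z)\to\widetilde H_n(Z)$ factors through the composite of $\iota$ with the forgetful map $\Omega^{U,G}_n\to\Omega^{SO,G}_n$.

{\rm(ii)} There is an $\Omega^U_*$--linear map $\lambda\colon\Omega^{U,G}_*\to\rO^U_*(Z)/\rO^U_{>d}(Z)$ such that $\lambda\iota$ is the quotient map. Thus, in degrees at most $d$, the module $\rO^U_*(Z)$ is a direct summand of $\Omega^{U,G}_*$.
\end{theorem}

\begin{proof}
We may take $Z$ to be a polyhedron in a Euclidean space of dimension $k\geq2$. Let $N$ be the double of a smooth regular neighbourhood of $Z$. It is a closed, connected, stably parallelizable $k$--manifold, and there are maps $i\colon Z\to N$ and $r\colon N\to Z$ with $ri\simeq\mathrm{id}$. Let $h\colon K\to N$ be a hyperbolization as above. Then $K=B\Gamma$ for a group $\Gamma$ as in Section~\ref{hyp}.

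The composite $MSp\to MU\to MSO$ is an equivalence after inverting $2$. So $\Omega^U_k(K)\to\Omega^{SO}_k(K)$ is onto after inverting $2$. Hence there are a closed unitary $k$--manifold $L$ and a map $\ell\colon L\to K$ whose degree is a power $2^a$.

Put $g=h\ell$, and let $g^!\colon\Omega^U_*(N)\to\Omega^U_*(L)$ be Poincar\'e dual to $g^*$. By the projection formula, $g_*g^!$ is the cap product with the class $w\in MU^0(N)$ dual to $[L,g]$. The difference $w-2^a$ restricts to zero on a point, so it is nilpotent. Therefore $g_*g^!$ is an automorphism of the submodule of $\Omega^U_*(N)$ formed by the elements of odd order. Each group $\rO^U_n(Z)$ is finite of odd order. We can thus define an $\Omega^U_*$--linear map
\[\sigma=\ell_*\,g^!\,(g_*g^!)^{-1}\,i_*\colon\rO^U_*(Z)\to\Omega^U_*(B\Gamma),\]
and it satisfies $(rh)_*\sigma=\mathrm{id}$. For a large finite quotient $G$ of $\Gamma$, let $\iota$ be the composite of $\sigma$ with $\Omega^U_*(B\Gamma)\to\Omega^U_*(BG)\to\Omega^{U,G}_*$.

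(i) There is nothing to prove for $n\leq1$. For $2\leq n\leq d$, apply Theorem~\ref{main}(i), with $m$ the order of $\widetilde H_*(Z)$. Then compose with the map $H_n(B\Gamma)\otimes\Z/m\to H_n(Z)$ induced by $rh$.

(ii) Let $F$ be the Postnikov truncation of $MU\wedge Z$ in degrees at most $d$. It is an $MU$--module with $\pi_*F=\rO^U_*(Z)/\rO^U_{>d}(Z)$. These groups are finite and vanish below degree two. Let $u\in F^0(B\Gamma)$ be the composite
\[\Sigma^\infty B\Gamma_+\xrightarrow{\ rh\ }\Sigma^\infty Z\to MU\wedge Z\to F .\]
Theorem~\ref{main}(ii) gives $\lambda$, and $\lambda\iota(x)=\langle u,\sigma(x)\rangle$ is the image in $\pi_*F$ of $(rh)_*\sigma(x)=x$.

We have imposed only finitely many conditions on $G$, so all of them hold for $G$ large.
\end{proof}

The following corollary answers, in every dimension $n\geq2$, the question in \cite{ASSU} of whether an oriented $G$--manifold with trivial fixed point data must bound.

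\begin{corollary}\label{summand}
Let $n\geq2$ and let $A$ be a finite abelian group of odd order. For some finite group $G$, both $\Omega^{U,G}_n$ and $\Omega^{SO,G}_n$ have a direct summand isomorphic to $A$ that consists of free actions on null-bordant manifolds.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{universal}(i) to the Moore space $Z$ with $\widetilde H_*(Z)=H_n(Z)=A$. Its Thom homomorphism is an isomorphism in degree $n$. The underlying manifolds are null-bordant because $\Omega^U_n$ and $\Omega^{SO}_n$ have no odd torsion.
\end{proof}

\begin{corollary}\label{dimension}
For every $k\geq1$, there is a finite group $G$ such that the flat dimension of $\Omega^{U,G}_*$ over $\Omega^U_*$ is at least $k$. The same then holds for the projective dimension.
\end{corollary}

\begin{proof}
Fix an odd prime $p$. Let $I=(p,v_1,\dots,v_{k-1})$, where $v_i\in\Omega^U_{2p^i-2}$ is a polynomial generator with all Chern numbers divisible by $p$. The toral class $(S^1)^k\to(B\Z/p)^k$ is annihilated by $I$. This is the elementary half of the Conner--Floyd conjecture; see \cite{CF} and \cite{RW}.

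Let $Z$ be the suspension of the $k$--fold smash power of a skeleton of $B\Z/p$ of large even dimension. Its reduced homology is a finite $p$--group. The toral class gives an element $x\in\rO^U_{k+1}(Z)$ with $Ix=0$ and with non-zero image in homology. By Theorem~\ref{universal}(i), there is a group $G$ with $\iota(x)\neq0$, and $I\iota(x)=0$ by linearity. The ideal $I$ is generated by a regular sequence of length $k$, so the Koszul resolution gives
\[\operatorname{Tor}_k^{\Omega^U_*}(\Omega^U_*/I,\Omega^{U,G}_*)\cong\{y\in\Omega^{U,G}_*:Iy=0\}\neq0 .\qedhere\]
\end{proof}

\begin{remark}
The prime $2$ is excluded from Theorem~\ref{universal} only because $K$ need not be unitary. The proof applies to every simply connected finite complex with finite reduced homology, provided that $K$ can be chosen stably parallelizable with $\pi_1K$ still virtually special. Stably tangential strict hyperbolizations have recently been constructed in \cite{BRR}; we do not claim the $2$--primary statement here. Our arguments also give no bound on the order of $G$ in Theorems~\ref{main}, \ref{volume} and~\ref{universal}.
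\end{remark}

\begin{thebibliography}{ASSU}

\bibitem[AB]{AB} M. Abouzaid, S. Bai, \emph{Bordism and resolution of singularities}, arXiv:2412.04451.

\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem[ASSU]{ASSU} A. \'Angel, E. Samperton, C. Segovia, B. Uribe, \emph{Oriented and unitary equivariant bordism of surfaces}, Algebr. Geom. Topol. 24 (2024), 1623--1654.

\bibitem[BM]{BM} E. Bierstone, P. Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. 128 (1997), 207--302.

\bibitem[Bo]{Bo} F. A. Bogomolov, \emph{The Brauer group of quotient spaces by linear group actions}, Math. USSR-Izv. 30 (1988), 455--485.

\bibitem[BRR]{BRR} M. Bustamante, E. Reyes, S. Riolo, \emph{Stably tangential strict hyperbolization}, arXiv:2604.05956.

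\bibitem[CD]{CD} R. Charney, M. Davis, \emph{Strict hyperbolization}, Topology 34 (1995), 329--350.

\bibitem[CF]{CF} P. E. Conner, E. E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem[F]{F} P. E. Frenkel, \emph{Fixed point data of finite groups acting on 3--manifolds}, Algebr. Geom. Topol. 3 (2003), 709--718.

\bibitem[HW]{HW} F. Haglund, D. Wise, \emph{A combination theorem for special cube complexes}, Ann. of Math. 176 (2012), 1427--1482.

\bibitem[JL]{JL} D. Juan-Pineda, I. Leary, \emph{On classifying spaces for the family of virtually cyclic subgroups}, Contemp. Math. 407 (2006), 135--145.

\bibitem[KT]{KT} D. Kan, W. Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology 15 (1976), 253--258.

\bibitem[LR]{LR} J.-F. Lafont, L. Ruffoni, \emph{Special cubulation of strict hyperbolization}, Invent. Math. 236 (2024), 925--997; arXiv:2206.03620.

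\bibitem[Ne]{Ne} W. Neumann, \emph{A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves}, Trans. Amer. Math. Soc. 268 (1981), 299--344.

\bibitem[RW]{RW} D. Ravenel, W. S. Wilson, \emph{The Morava $K$--theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math. 102 (1980), 691--748.

\bibitem[RZ]{RZ} L. Ribes, P. Zalesskii, \emph{Profinite groups}, second edition, Springer, 2010.

\bibitem[Sa]{Sa} E. Samperton, \emph{Free actions on surfaces that do not extend to arbitrary actions on 3--manifolds}, C. R. Math. Acad. Sci. Paris 360 (2022), 161--167.

\bibitem[So]{So} T. Soma, \emph{The Gromov invariant of links}, Invent. Math. 64 (1981), 445--454.

\bibitem[Su]{Su} H. Sun, \emph{Virtual domination of 3--manifolds II}, arXiv:2110.10653.

\bibitem[U]{U} B. Uribe, \emph{The evenness conjecture in equivariant unitary bordism}, Proceedings of the International Congress of Mathematicians (Rio de Janeiro, 2018), World Scientific, 2018.

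\bibitem[WZ]{WZ} H. Wilton, P. Zalesskii, \emph{Distinguishing geometries using finite quotients}, Geom. Topol. 21 (2017), 345--384; arXiv:1411.5212.

\end{thebibliography}

\end{document}
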